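\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{geometry}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Collapse of infinite particle systems]{Finite time collapse of infinite particle systems\\ with a smooth interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Newton's equations for infinitely many particles in $\R^d$, $d\ge4$, with a smooth non-negative pair potential of finite range can break down in finite time. There are initial data with bounded density and bounded velocities for which infinitely many particles reach the unit ball. For such interactions global solutions were constructed by Lanford \cite{La} in dimension one, by Fritz and Dobrushin \cite{FD} in dimension two, and by Caglioti, Marchioro and Pulvirenti \cite{CMP} in dimension three. Our result answers the existence question in the negative in all the remaining dimensions.
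\end{abstract}

\maketitle

\section{The infinite Newton system}

This paper constructs a solution which collapses in finite time for the system
\begin{equation}\label{eq:newton}
\begin{cases}
\ddot q_i(t)=-\sum_{j\ne i}\nabla\phi\big(q_i(t)-q_j(t)\big),\qquad i\in\mathbb N,\\
q_i(0)=q_i^0,\quad \dot q_i(0)=v_i^0,
\end{cases}
\end{equation}
where $q_i\in\R^d$ and $d\ge4$. Here $\phi$ is a smooth, bounded, repulsive potential of finite range (see Hypothesis \ref{hyp}), and the initial condition satisfies
\begin{equation}\label{eq:data}
\sup_i|v_i^0|<\infty,\qquad \sup_{x\in\R^d}\#\{i:\ |q_i^0-x|\le1\}<\infty .
\end{equation}
System \eqref{eq:newton} is the basic microscopic model of non-equilibrium statistical mechanics. Its total energy is infinite, so the conservation laws do not prevent the energy of larger and larger regions from being handed to a few particles. If this happens quickly enough, infinitely many particles enter a bounded set and the equations lose their meaning.

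The existence theory starts with Lanford \cite{La}, who treated bounded forces on the line. For almost every configuration of an equilibrium state the dynamics exists in any dimension \cite{MPP,Al}, and Siegmund-Schultze \cite{SS} obtained almost sure existence for translation invariant states. Results for explicit classes of data such as \eqref{eq:data} depend on the dimension. Dobrushin and Fritz \cite{DF,FD} observed that if $R$ bounds the displacement of the particles, then the energy in a ball of radius $R$ remains of order $R^d$. Velocities are therefore at most of order $R^{d/2}$, and this closes the estimate when $d\le2$. Caglioti, Marchioro and Pulvirenti \cite{CMP} reached $d=3$ for bounded non-negative potentials of finite range, using the fact that a bounded force has little time to act on a fast particle. Their theorem was extended to bounded superstable potentials of long range in \cite{CMS}. Accounts of the subject can be found in \cite[Appendix]{BCM} and in the introduction of \cite{BM}.

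The idea that energy might be concentrated by a hierarchy of collisions goes back to Fritz and Dobrushin \cite{FD}, whose three-dimensional example involves hard cores. A hard core can deflect a particle of any speed. A bounded potential cannot, and to our knowledge neither an existence theorem nor a counterexample was known for bounded potentials and data \eqref{eq:data} in any dimension $d\ge4$.

Our purpose is to show that the restriction $d\le3$ in \cite{CMP} cannot be removed (Theorem \ref{thm:main}). The construction runs backwards in time and uses clusters of almost coincident particles. A cluster of $M$ particles stores an energy of order $M^2$. When it breaks up, the fragments have speed of order $\sqrt M$, and in a time $T$ they spread over a volume $(\sqrt M\,T)^d$. For $d=4$ this dilutes the energy to a bounded density only if $T$ is of order one, so infinitely many scales would take infinite time. We gain a small power of $M$ by transferring the energy to clusters which are faster than the square root of their mass. The transfer needs many auxiliary clusters at one place, and these have to be dispersed in their turn. The main step, Proposition \ref{prop:step}, closes this loop. It reduces the dispersal of a group of clusters of mass $m$ to finitely many problems of the same kind, with smaller masses and in disjoint balls. A fixed point argument of Lyapunov--Perron type then turns the resulting scheme into an exact solution.

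The data we obtain are very special. Whether collapse has probability zero in dimension $d\ge4$ for natural non-equilibrium states, such as local Gibbs states, is a question which our method does not address.

\section{Definition and Properties of Collision Diagrams}

In this section we introduce diagrams of point collisions. We show that unwanted encounters can be avoided in them, and that their vertices can be replaced by true two-body motions. We work in $\R^4$, and $s$ denotes the reversed time. The equations of motion are the same in $s$ as in $t$.

\begin{hypothesis}\label{hyp}
The potential $\phi(x)=\Phi(|x|)$ is of class $C^3$, $\Phi'<0$ on $(0,1)$ and $\Phi=0$ on $[1,\infty)$. There are $\phi_0,\gamma,r_*>0$ such that $\Phi(r)=\phi_0-\gamma r^2/2$ for $r\le r_*$.
\end{hypothesis}

\begin{example}
Let $\chi$ be smooth and non-increasing, equal to $1$ on $[0,1/2]$, positive on $[0,1)$ and zero on $[1,\infty)$. Then $\Phi(r)=(1-r^2)\chi(r)$ gives a $C^\infty$ potential which satisfies both Hypothesis \ref{hyp} and the assumptions of \cite{CMP}.
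\end{example}

A \emph{cluster} of mass $M$ is a set of $M$ particles with the same position and velocity. It remains a cluster for all times, and clusters move according to
\begin{equation}\label{eq:clusters}
\ddot X_i=-\sum_jM_j\nabla\phi(X_i-X_j).
\end{equation}
Consider a collision between a cluster of mass $M$, called the \emph{carrier}, and a cluster of mass $c\le M$, called the \emph{piece}. Let the velocity of the carrier change from $u$ to $u+J/M$, and that of the piece from $v+J/c$ to $v$. Conservation of energy reads
\begin{equation}\label{eq:energy}
J\cdot(u-v)=\tfrac12\big(c^{-1}-M^{-1}\big)|J|^2 .
\end{equation}
We write $g=|u-v|$.

\begin{lemma}\label{lem:collision}
There is $\delta>0$ with the following property. If \eqref{eq:energy} holds and
\begin{equation}\label{eq:small}
0<|J|\le\delta c\min(g,M/g),
\end{equation}
then \eqref{eq:clusters} has a two-cluster solution with these incoming and outgoing velocities, along which $|D^2\phi(X_1-X_2)|\le\gamma/4$. The distance $|X_1-X_2|$ is at most $2$ only during a time interval of length at most $C/g$. During that interval both clusters and their four asymptotic uniform motions are within distance $C$ of each other.
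\end{lemma}

\begin{proof}
The relative position solves $\ddot r=-(M+c)\nabla\phi(r)$. By \eqref{eq:energy} the incoming and outgoing relative velocities have the same modulus $g'\in[g/2,2g]$. By \eqref{eq:small} the angle between them is at most $C\delta\min(1,\eta)$, where $\eta=(M+c)/g'^2$.

Fix $p_0\in(1/2,1)$ such that $|D^2\phi|\le\gamma/4$ for $|x|\ge p_0$. As the force is repulsive, $|r|$ never falls below the impact parameter $p$, and the deflection angle is a continuous function of $p\in[p_0,1]$ and $\eta>0$. It vanishes at $p=1$. At $p=p_0$ it is positive, is asymptotic to a positive multiple of $\eta$ as $\eta\to0$, and tends to the hard sphere value as $\eta\to\infty$. Hence it is at least $C^{-1}\min(1,\eta)$ there, and for small $\delta$ the required angle is attained at some $p\in[p_0,1]$.

The angular momentum is $pg'$ and the polar angle varies by at most $\pi$, which bounds the time spent in $|r|\le2$. The last assertion follows because $|\dot r|\le g'$ and the centre of mass moves uniformly.
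\end{proof}

The second elementary process is the \emph{splitting} of a cluster of mass $M=M_1+M_2$ and velocity $u$ in the direction of a unit vector $n$. Let $\rho$ solve $\ddot\rho=-\Phi'(\rho)$, with $\rho(s)=\frac12r_*e^{\sqrt\gamma s}$ for $s\le0$. Then
\begin{equation}\label{eq:split}
X_1-X_2=\rho\big(\sqrt M(s-\tau)\big)\,n
\end{equation}
gives a solution of \eqref{eq:clusters}. We call $\tau$ the time of the splitting. The two parts reach distance $2$ within a further time $C/\sqrt M$, and their final velocities are
\[
u+\frac{M_2}{M}\sigma(M)n,\qquad u-\frac{M_1}{M}\sigma(M)n,\qquad\text{where }\sigma(M)=\sqrt{2\phi_0M}.
\]

We now fix the scales. Let $\eps>0$ be a small absolute constant. To a large power of two $m$, called the \emph{size}, we associate
\begin{equation}\label{eq:scales}
\begin{gathered}
b=m^\eps,\qquad N=b^{48.5},\qquad R=\sqrt m\,b^{12.25},\qquad T=b^{-0.05},\\
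\Lambda=e^{\sqrt{\log m}},\qquad h=m^{1/4},\qquad\kappa=b^{-1000}\sqrt m .
\end{gathered}
\end{equation}
For another size $c$ we write $N(c)$, $R(c)$ and so on. In an exponent of $b$ the letter $C$ denotes an absolute constant, independent of $\eps$, and $\eps$ is so small that $b^C\le m^{1/2000}$ for all such constants that occur. Other constants may depend on $\phi$. We write $A\asymp B$ for equality up to constant factors, and $A\lesssim B$, $A\approx B$ for inequality and equality up to factors $C(\log m)^C$. All sizes are sufficiently large in terms of $\eps$ and $\phi$. In particular $\Lambda$ dominates the powers of $\log m$, and every fixed positive power of $m$ dominates the powers of $\Lambda$.

A \emph{diagram} is a finite system of point masses which move uniformly along \emph{legs} joined at \emph{vertices}. At a vertex there is an instantaneous splitting, or an instantaneous collision which satisfies \eqref{eq:energy}, and \eqref{eq:small} with $\delta/2$ in place of $\delta$. Distances between legs and vertices always refer to the corresponding segments and points of $\R^4$, regardless of time.

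Some incoming legs are given, and their endpoints are the \emph{initial vertices}. All other masses which enter the diagram are \emph{new}. A new mass moves uniformly from time $0$ to its first vertex. Since the state at $s=0$ is at our disposal, it can be introduced wherever it is needed. A mass which undergoes no further vertex is \emph{released}. Its leg ends at a prescribed time, and we count this endpoint as a vertex.

Our diagrams are built from four moves, each containing a small random perturbation. The notation $\zeta\perp y$ means that $\zeta$ is freshly sampled from the uniform law on a ball of radius $1/10$ in the hyperplane $y^\perp$, centred at a unit vector. In $\zeta\perp y\ [y']$ the centre is also orthogonal to $y'$. When we solve \eqref{eq:energy} we always take the small solution.

\smallskip
\emph{Turn.} Let $J_*$ be the solution of \eqref{eq:energy} with $v=0$ which gives the carrier a prescribed direction. Let $J$ be the solution with $v=0$ whose component in $u^\perp$ is that of $J_*$ plus $c\kappa\zeta$, where $\zeta\perp u\ [J_*]$. Thus $|J|\ge c\kappa/2$. The piece is new and is released with velocity $v=\kappa\zeta'$, $\zeta'\perp J$, so that \eqref{eq:energy} still holds. The carrier gains the kinetic energy $|J|^2/2c$.

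\smallskip
\emph{Push.} Here $v=w$, where $w$ makes an angle in $[\pi/4,3\pi/4]$ with $u$. Let $n$ be the unit vector in the plane of $u$ and $w$ with $n\cdot(u-w)=0$ and $n\cdot u>0$. The component of $J$ in $(u-w)^\perp$ is $c(\xi n+\kappa\zeta)$, where $\zeta\perp u-w$. The number $\xi$, with $|\xi|\le|w|/10$, is the \emph{strength} of the push. The piece is new. Either it is released, in which case $w$ is first replaced by $w+\kappa\zeta'$ with $\zeta'\perp w$, or it becomes a \emph{messenger} and flies to a stop.

\smallskip
\emph{Stop.} A messenger with velocity $w$ collides with a second carrier and is released with a velocity $v$ whose component in $u^\perp$ is $\kappa\zeta$, $\zeta\perp u\ [w]$. Here $J=c(w-v)$, and the remaining component of $v$ is determined by \eqref{eq:energy}, which becomes
\begin{equation}\label{eq:stop}
v\cdot u=w\cdot u-\tfrac12|w|^2+\tfrac12|v|^2+\tfrac{c}{2M}|w-v|^2 .
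\end{equation}
The places and times of the push and of the stop are fixed first, by the legs of the two carriers, and they determine $w$.

\smallskip
\emph{Splitting.} The prescribed direction $n$ is replaced by the direction of $\sigma(M)n+\kappa\zeta$, $\zeta\perp n$. We use this move either with $n=u/|u|$, or at an initial vertex with $M_1=M_2$ and $|u|\le\sigma(M)/10$.

\begin{definition}\label{def:standard}
A diagram built from these moves is \emph{standard of size $m$} if the following holds for all values of the perturbations.
\begin{enumerate}
\item There are at most $b^C$ vertices and all times lie in $[0,1]$. Masses lie in $[b^{-C}m,b^Cm]$. Speeds and the numbers $g$ lie in $[b^{-C}\sqrt m,b^C\sqrt m]$. Released legs have length at least $h$.
\item The length of a leg of a carrier between two moves is a prescribed non-negative number plus an independent variable, uniform on $[h,2h]$. The leg is \emph{short} if the prescribed number is zero. Every push, stop and non-initial splitting is joined by short legs to a turn before it and a turn after it.
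\item The first vertex of a new carrier is displaced by a vector which is uniform in the ball of radius $h$, and its velocity $u$ is changed by $\kappa\zeta$, $\zeta\perp u$.
\item A messenger flies for a time at least $T$. At both of its collisions $M\le Cg^2$ and $c\le b^{-50}g^2$.
\end{enumerate}
\end{definition}

The prescribed quantities may depend on the perturbations sampled earlier, but not on the vectors $\zeta'$ of the turns. A move is sampled together with the lengths of its outgoing legs. If these are not yet known, the move is postponed and its unperturbed outcome is used in the meantime. The two turns which precede a push and its stop are sampled together.

\begin{lemma}\label{lem:separation}
Consider a standard diagram of size $m$, and a family $\mathcal F$ of at most $m^{1/1000}$ segments which contains the given incoming legs. Suppose that
\begin{equation}\label{eq:sep}
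\dist(x,x')\ge m^{3/16},\qquad\dist(x,I)\ge m^{1/8}
\end{equation}
for all distinct initial vertices $x,x'$ and all $I\in\mathcal F$ not ending at $x$. Then the perturbations can be chosen so that \eqref{eq:sep} holds for all vertices and for all legs and members of $\mathcal F$. Moreover, each constructed leg is at distance at least $m^{1/16}$ from every leg or member of $\mathcal F$ with which it shares no vertex.
\end{lemma}

\begin{proof}
We sample in the order of the construction, but leave the vectors $\zeta'$ of the turns to the end. Given the past, a velocity $v$ determined by a fresh $\zeta$ or $\zeta'$ lies in a given ball of radius $\eta\sqrt m$ with probability at most $b^C\eta^3$. Covering a plane by balls, we get
\begin{equation}\label{eq:diffuse}
\mathbb P\big(\dist(v,\Pi)\le\eta|v|\big)\le b^C\eta
\end{equation}
for every two-dimensional subspace $\Pi$.

Suppose that the required bounds hold so far, and that a leg with velocity $v$ is attached to a vertex $x$. Three things can go wrong. The leg may pass within $m^{1/16}$ of an old segment not ending at $x$, which is at distance at least $m^{1/8}$ from $x$. It may pass within $m^{1/8}$ of another old vertex, which is at distance at least $m^{3/16}$ from $x$. Finally, the vertex at its other end, which is at distance at least $m^{1/4}$ from $x$, may fall within $m^{3/16}$ of an old segment or vertex. In each case $v$ makes an angle $O(m^{-1/16})$ with a plane containing $x$ and the old object. By \eqref{eq:diffuse} this has probability at most $b^Cm^{-1/16}$.

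Two legs determined by the same perturbation leave their vertex at an angle of at least $b^{-C}$, so they create no further condition. Indeed, the two legs of the piece in a turn form an obtuse angle. In a push the legs are nearly parallel to $u$ and to $w$. In a stop the two velocities have components of opposite signs along the centre of the ball of $\zeta$, and that of $v$ is at least $\kappa/2$. In a splitting the velocities are nearly opposite, or their exterior product has norm at least $\kappa|u|/2$.

The first vertex of a new carrier falls within $m^{3/16}$ of a given old object with probability $O(m^{-1/16})$. It remains to consider a messenger. Given the past before the two preceding turns, its endpoints are independent. Each has density at most $b^Ch^{-4}$, supported in a ball of radius $2h$. For a fixed difference of the endpoints, the translates of the segment which pass within $m^{1/8}$ of a given line form a set of volume $O(m^{1/4}h^2)$ in that ball. By Fubini's theorem this event has probability at most $b^Cm^{-1/4}$.

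The total probability of a failure is at most $b^Cm^{1/1000-1/16}<1$.
\end{proof}

\begin{lemma}\label{lem:realization}
In a standard diagram, each collision can be replaced by an exact two-cluster solution and each splitting by the solution \eqref{eq:split}, in such a way that the asymptotic uniform motions of consecutive vertices agree. The given incoming legs are unchanged, and positions and velocities on the other legs change by at most $b^C$. The conclusions of Lemma \ref{lem:collision} hold at all collisions, with $\gamma/3$ in place of $\gamma/4$.
\end{lemma}

\begin{proof}
We treat the vertices in the order of the construction. We maintain the property that after a turn the carrier has exactly its velocity in the diagram. Let $E\ge1$ bound the errors in the positions of the carriers so far. A splitting, or a collision in which the carrier has the correct velocity and the piece is new and released, is realized by a translate of the exact solution. This increases $E$ by at most $C$.

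Consider a push and its stop. Translate the two solutions given by Lemma \ref{lem:collision} so that they match the incoming motions of the two carriers. They give two uniform motions for the messenger, with the same velocity and at distance $O(E)$. Join the position at the end of the first collision to the position at the beginning of the second. This changes the velocity of the messenger by $O(E/T)$.

At the stop we solve the initial value problem with the new velocity. Since $M\le Cg^2$ and the collision lasts a time $O(1/g)$, Gronwall's lemma shows that positions change by $O(E/Tg)=o(1)$ and velocities by $O(E/T)$. At the push we prescribe the initial state of the carrier and the final state of the messenger. During the collision the path of the messenger depends on that of the carrier with Lipschitz constant $O(1)$, while the converse dependence has constant $O(c/g^2)=o(1)$. The contraction principle gives a solution with the same estimates. By conservation of momentum, the momentum of each carrier changes by $O(cE/T)$.

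These errors last for one short leg and increase $E$ by at most $b^Cm^{-1/4}E$. At the next turn we change $J$ by $O(cE/T)$ to restore the velocity of the carrier. We then restore \eqref{eq:energy} by changing $v$ in the direction of $J$. Since $|J|\ge c\kappa/2$, the change of $v$ is at most $b^CE$, and Lemma \ref{lem:collision} applies. This affects only the two legs of a new piece. As there are at most $b^C$ vertices, $E$ remains bounded by $b^C$.
\end{proof}

We call the result the \emph{realized} diagram, and its asymptotic segments the realized legs. On the whole leg which precedes a splitting we let the two parts move according to \eqref{eq:split}. If $D$ is the duration of this leg, then
\begin{equation}\label{eq:leg}
\sqrt{\gamma M}\,D\ge b^{-C}m^{1/4}.
\end{equation}
The realized motion therefore has an exponentially small jump at the beginning of the leg. These jumps will be removed in Proposition \ref{prop:shadow}.

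\section{The Evolution Problem in Dimension Four}

We call a solution of \eqref{eq:newton} on a compact time interval \emph{tempered} if
\[
|\dot q_i(t)|\le C(1+|q_i^0|)^\alpha\qquad\text{for some }0\le\alpha<\frac2{d+2},
\]
uniformly in $i$ and $t$. This includes the solutions considered in the existence theory, whose local energies grow logarithmically in space. The \emph{partial dynamics} of radius $r$ is the evolution of the finite system of particles with $|q_i^0|\le r$. The following result is a special case of \cite{CMP}. We recall it for comparison only.

\begin{theorem}
Let $d\le3$ and let $\phi$ satisfy Hypothesis \ref{hyp}. For all data satisfying \eqref{eq:data}, the partial dynamics converge to a global solution of \eqref{eq:newton}, which is tempered on every compact time interval.
\end{theorem}

Our main result is that this fails in every higher dimension.

\begin{theorem}\label{thm:main}
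Let $d\ge4$ and let $\phi$ satisfy Hypothesis \ref{hyp}. There are $T_*\in(0,1)$ and initial data satisfying \eqref{eq:data} with the following properties.
\begin{enumerate}
\item Problem \eqref{eq:newton} has a solution on $[0,T_*)$. On each interval $[0,\Theta]$ with $\Theta<T_*$ its velocities are uniformly bounded, and it is the only tempered solution.
\item For this solution, $\#\{i:\ |q_i(t)|\le1\}\to\infty$ as $t\uparrow T_*$.
\item There is no tempered solution on $[0,T_*]$. Along a sequence of radii, the number of particles which the partial dynamics places in the unit ball at time $T_*$ tends to infinity.
\end{enumerate}
\end{theorem}

Fix a small constant $\delta_0>0$, depending on $\phi$, and then a large $m_0$. Put $T_*=T(\sqrt{m_0})$. The proof is a recursion on the following objects.

\begin{definition}\label{def:task}
A \emph{task} of size $m\ge m_0$ consists of a ball $B(z,R)$, at most $N$ clusters of mass $m$, and a family $\mathcal F$ of at most $m^{1/1000}$ segments, subject to the following conditions.
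\begin{enumerate}
\item Each cluster moves uniformly, with speed at most $2\delta_0\sqrt m$, on a leg which begins before time $T/\Lambda$ and ends at time $T$.
\item There are points $z_1,z_2\in B(z,2\delta_0\sqrt m\,T)$ such that each leg ends within distance $b^{-20}\sqrt m\,T$ of one of them.
\item The legs belong to $\mathcal F$, and their endpoints at time $T$ satisfy \eqref{eq:sep}.
\end{enumerate}
A \emph{final task} has a size $m\in[\sqrt{m_0},m_0)$. It consists of at most $N$ clusters of mass $m$ and speed at most $2\delta_0\sqrt m$, whose legs end at time $T_*$ and lie in $B(z,R/2)$.
\end{definition}

Accordingly, the leg of a released piece of mass $c$ will end at time $T(c)$ if $c\ge m_0$, and at time $T_*$ otherwise.

In the constructions below a carrier is kept on a prescribed line by turns, and its speed is at least $b^{-70}\sqrt m$. The perturbations and the short legs displace it, and change the velocities of the messengers, by $O(b^{-500}\sqrt m)$. We call such errors \emph{negligible} and omit them from the estimates.

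We first describe how to \emph{dismantle} a carrier of mass $M_0$, moving in a direction $\omega$, into pieces of mass $c$, where $c$ divides $M_0$. Put
\[
u_k=(1-1/k)\,\sigma(kc)\quad(k\ge2),\qquad u_1=b^{-30}\sqrt c .
\]
Suppose that the current mass is $M=kc$. As long as the speed differs from $u_k$ by more than $b^{-40}\sqrt c$, we apply a push followed by a turn back to $\omega$. The strength is chosen in the range
\begin{equation}\label{eq:strength}
|\xi|\le\delta_1\min\big(|u|,|w|,M/g\big)
\end{equation}
so as to bring the speed as near as possible to $u_k$; here $\delta_1$ is a small constant. When the speed has been adjusted and $k\ge2$, we split off a piece of mass $c$ backwards and turn again to $\omega$. By the choice of $u_k$ this piece is almost at rest. When $k=1$ we release the carrier itself. All the pieces released in this procedure, apart from those of the pushes, have speed at most $2b^{-30}\sqrt c$. A \emph{round} is a push or a splitting together with the following turn.

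\begin{lemma}\label{lem:dismantle}
For small $\delta_1$ all these collisions satisfy \eqref{eq:small} with $\delta/2$. Moreover:
\begin{enumerate}
\item Suppose that $M_0\asymp b^{60}c$, that the initial speed is $\asymp\sqrt{M_0}$, and that $|w|\approx\sqrt{M_0}$ in all pushes. When the speed is $|u|$, the number of remaining rounds is $\lesssim|u|\sqrt{M_0}/c$.
\item Suppose that the initial speed $U$ satisfies $\sigma(M_0)\le U\le M_0/\sqrt c$, and that $|w|=\delta_0\sqrt c$ in all pushes. Then the number of rounds is $\lesssim M_0U^2/c^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
In a push we have $g\asymp|u|+|w|$ and $u\cdot n=|u\wedge w|/g\asymp\min(|u|,|w|)$. The component of $J$ along $u-w$ is $O(c\xi^2/g)$. Hence the kinetic energy of the carrier changes by $c\xi\,u\cdot n+O(c\xi^2)$. The following turn has impulse $O(c|\xi|)$ and adds $O(c\xi^2)$. By \eqref{eq:strength} both collisions satisfy \eqref{eq:small} with $\delta/2$, and the round changes the kinetic energy by
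\begin{equation}\label{eq:gain}
\asymp c\,\xi\min(|u|,|w|).
\end{equation}
This is a small fraction of the kinetic energy. For each $k$ at most one push has less than the maximal strength.

(1) The maximal strength is $\approx M/\sqrt{M_0}$. By \eqref{eq:gain} such a push changes the speed by $\approx c/\sqrt{M_0}$. After the splitting of the mass $lc$ the speed is $\sigma(lc)$. So at mass $kc$ the total change of speed still required is
\[
\big||u|-u_k\big|+\sum_{l=2}^k\big(\sigma(lc)-u_{l-1}\big)\le C|u| .
\]
Here we used $\sigma(lc)-u_{l-1}\le C\sqrt{c/l}$, and $|u|\asymp\sqrt{kc}$ for $k\ge2$. There are at most $2k\lesssim|u|\sqrt{M_0}/c$ other rounds.

(2) If $k\ge2$ or $|u|\ge\sqrt c$, the maximal strength is $\asymp\sqrt c$, and such a push removes an energy $\asymp c^2$. The total energy to be removed is at most $M_0U^2/2+C\sum_kkc^2\le CM_0U^2$. In the remaining case each maximal push reduces the speed by a fixed factor, so $O(\log b)$ of them suffice. There are at most $2M_0/c$ other rounds.
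\end{proof}

We shall use thirteen generations of carriers. Rounding masses to powers of two, we set
\[
M_j\asymp(b^2\Lambda)^jm\quad(0\le j\le11),\quad M_0=\frac m2,\qquad V=\frac R{\Lambda T},\qquad a\asymp\frac{\Lambda b^4M_{11}^2}{V^2}.
\]
A new carrier of generation $j\in\{1,\dots,11\}$ has mass $M_j$ and speed $\sqrt{M_j}$. A new carrier of generation $12$ has mass $a$ and speed $V$. Let $c_*$ be the least power of two with $N(c_*)c_*^2\ge\Lambda aV^2$. Up to powers of $\Lambda$,
\begin{equation}\label{eq:exponents}
M_{11}=mb^{22},\quad V=\sqrt m\,b^{12.3},\quad a=mb^{23.4},\quad \frac aV=\sqrt m\,b^{11.1},\quad c_*=mb^{-1/4+O(\eps)} .
\end{equation}
We have $aV^2\asymp\Lambda^{23}m^2b^{48}$ and $R(c)^4=N(c)c^{2+\eps/2}$. Therefore
\begin{equation}\label{eq:packing}
R(c_*)^4\le C\Lambda^{24}b^{-1/2}(c_*/m)^{\eps/2}R^4\le b^{-1/2-\eps/10}R^4 .
\end{equation}
This inequality is what lets the recursion fit into four dimensions.

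\begin{lemma}\label{lem:station}
A carrier of mass $a$ and speed in $[V/2,2V]$ can be dismantled within a negligible distance of any given point of its line, called its \emph{station}. At most $N(c_*)$ pieces of mass $c_*$ are released. Each has a velocity within $2b^{-30}\sqrt{c_*}$ of $0$ or of a fixed vector of length $\delta_0\sqrt{c_*}$. The new pieces arrive with speeds $O(\sqrt{c_*})$.
\end{lemma}

\begin{proof}
Use only short legs, and release the pieces of all pushes with the same velocity $w$, orthogonal to the line and of length $\delta_0\sqrt{c_*}$. By \eqref{eq:exponents}, Lemma \ref{lem:dismantle}(2) applies. The number of pieces is $\lesssim aV^2/c_*^2\le N(c_*)/\Lambda$. The last assertion follows from \eqref{eq:strength}.
\end{proof}

The next lemma passes the energy of $b^4$ carriers to one carrier of the next generation. Put $r_j=\sqrt{M_j}\,T$ and $t_j=(\log m)^jT$.

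\begin{lemma}\label{lem:layer}
Let $0\le j\le11$, $M=M_j$, $r=r_j$, and let $c\asymp b^{-60}M$ be a power of two. Consider at most $b^4$ carriers of mass $M$ and speed $\asymp\sqrt M$, called the \emph{children}. Suppose that they start in $B(0,r/2)$ before time $2t_j$, and move in directions $\omega_i$ within distance $b^{-19}r$ of the rays $\R_+\omega_i$. Let the unit vector $e$ make an angle in $[0.1,0.3]$ with each $\omega_i$.

Then the children can be dismantled into pieces of mass $c$ before time $2t_{j+1}$, all messengers being stopped by one new carrier of generation $j+1$, the \emph{parent}. The parent moves along $\R e$ in the direction $e$, and its speed changes by a factor at most $2$. The pieces are released with speeds at most $2b^{-30}\sqrt c$, in groups of at most $N(c)$. Each group is released within a negligible distance of a point, called its \emph{site}. The sites lie on the lines of the children and of the parent, at distances between $r/2$ and $3r$ from the origin. Sites on the same line are at least $b^{-16}r/2$ apart.
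\end{lemma}

\begin{proof}
Let $\mu$ and $U$ be the mass and the current speed of the parent, and put $\nu=U/\sqrt M$. As long as $U$ is within a factor $2$ of its initial value, the definitions and \eqref{eq:exponents} give
\begin{equation}\label{eq:parent}
\nu\ge b,\qquad\mu/U\ge b^{0.05}\sqrt M,\qquad\mu U^2\gtrsim\Lambda b^4M^2,\qquad M\le\mu\le CU^2 .
\end{equation}
We time the parent to pass the point $re$ at time $t_{j+1}$. We treat the children one after another.

\emph{The children.} Put $\bar N=N(c)/\Lambda$, so that $b^{48.4}\le\bar N\le b^{48.5}$, and put $L=b^{-16}r$ and $\bar u=\bar Nc/\sqrt M$. A child is dismantled in \emph{sessions} of $\bar N$ rounds, with short legs. Each session begins with a turn, and between two sessions the child travels the distance $L$. If the speed is at most $\bar u$ at the end of a session, we prolong this session until the dismantling is complete.

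We shall see that $|w|\approx\sqrt M$, so that Lemma \ref{lem:dismantle}(1) applies. Every session then has $\lesssim\bar N$ rounds, and there are $\lesssim b^{11.6}$ sessions. If $l\ge1$ sessions remain, the speed is $\gtrsim l\bar u$. From its first session to its last, the child therefore covers a distance $\lesssim b^{-4.4}r$ in a time
\begin{equation}\label{eq:childtime}
\lesssim\sum_l\frac L{l\bar u}\lesssim b^{-4.4}T .
\end{equation}
The first session will take place at a distance between $0.9r$ and $2.5r$ from the origin. So all sessions of the children take place before time $Ct_j$, which is much smaller than $t_{j+1}$.

\emph{The messengers.} Let a session begin at the point $X$ at time $s$. Extend the current uniform motion of the parent to this time, and let $pe$ be its position. Define
\[
f=p+|X-pe|,\qquad s'=s+\frac{f-p}U,\qquad w=\frac{fe-X}{s'-s}.
\]
The parent is at $fe$ at time $s'$. Also $|w-Ue|=U$, that is,
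\begin{equation}\label{eq:aim}
Ue\cdot w=\tfrac12|w|^2 .
\end{equation}
We have $\dist(X,\R e)\asymp r$ and $X\cdot e-p\asymp Ut_{j+1}\approx\nu r$. Hence
\begin{equation}\label{eq:foot}
0\le f-X\cdot e\lesssim\frac r\nu,\qquad 0\le\frac{\partial f}{\partial p}\lesssim\frac1{\nu^2},\qquad0.9\le\omega_i\cdot\nabla_Xf\le1 .
\end{equation}
It follows that $s'-s\asymp t_{j+1}$, that $|w|\approx\sqrt M$, and that $w$ is almost orthogonal to $e$. So $w$ is allowed in a push. The parent stops the messengers of this session, in their order, at the site $fe$, using short legs. Their velocities differ negligibly from $w$. Condition (4) of Definition \ref{def:standard} holds at the stops by \eqref{eq:parent}. It holds at the pushes because $g\asymp|u|+|w|$ and $|u|\asymp\sqrt{kc}$ for $k\ge2$.

\emph{The parent.} Before each stop we turn the parent to the direction $e'$, close to $e$ and in the plane of $e$ and $w$, for which $Ue'\cdot w=|w|^2/2$. By \eqref{eq:aim}, $e'=e$ at the first stop. Put $\beta=c\sqrt M/(\mu U)\le Cb^{-61}$. A collision with impulse $\lesssim c\sqrt M$ satisfies \eqref{eq:small} with $\delta/2$, by \eqref{eq:parent}. A stop is such a collision, and so is a turn by an angle $\lesssim\beta$. Each of them changes the direction of the parent by $\lesssim\beta$ and its energy by $\lesssim cM$. So it changes $\log U$ by $\lesssim\beta/\nu$, and $e'$ by $\lesssim\beta/\nu^2$.

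Consequently one turn by an angle $\lesssim\beta$ suffices between two stops. By \eqref{eq:stop} the stopped pieces have speed $\lesssim\beta\sqrt M\lesssim b^{-31}\sqrt c$. At the end of the session at most $\bar N$ further such turns restore the direction $e$. Each of the two sites thus receives $\lesssim\bar N$ pieces, which is less than $N(c)$. By \eqref{eq:parent} the change of $\log U$ is $\lesssim\bar NcM/(\mu U^2)\lesssim b^{-15.5}$ in one session, $\lesssim b^{-4}/\Lambda$ for one child, and $\lesssim1/\Lambda$ in total. In particular \eqref{eq:parent} holds throughout.

\emph{The order of the sites.} It remains to check that $f$ increases from one session to the next. A change $\eta$ of $\log U$ changes $p$ by $\lesssim\eta\nu r$, and hence $f$ by $\lesssim\eta r/\nu$. For one session this is $\lesssim b^{-16.5}r$. By \eqref{eq:foot} the advance of the child increases $f$ by at least $0.9L$, and the passage of time can only increase $f$. So $f$ increases by at least $L/2$.

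By \eqref{eq:childtime} and \eqref{eq:foot}, the total increase of $f$ for one child is
\[
\lesssim b^{-4.4}r+\nu^{-2}Ub^{-4.4}T+b^{-4}r/\nu\lesssim b^{-4.4}r .
\]
We begin the first session of the $i$-th child when $f=(1+ib^{-4})r$. This value is reached, because $f$ increases continuously along the motion of the child and starts below $r$. The sites of the parent are then ordered and separated as claimed, and the parent passes the last one before time $2t_{j+1}$.
\end{proof}

\begin{proposition}\label{prop:step}
For every task of size $m\ge m_0$ there is a standard diagram of size $m$, with the legs of the task as its given incoming legs, which satisfies the conclusion of Lemma \ref{lem:separation}. Its realization lies in $B(z,R/2)$, and its released pieces form tasks or final tasks of sizes
\[
b^{-61}m\le c\le b^{-1/5}m .
\]
Their balls are disjoint and contained in $B(z,R)$. The family of segments of each new task consists of all members of $\mathcal F$ and all realized legs which meet its ball.
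\end{proposition}

\begin{proof}
Let $e_1,e_2$ be orthogonal unit vectors. We assign each cluster to one of the points $z_i$ of Definition \ref{def:task}, and split it at time $T$ into halves, in a direction within angle $1/200$ of $e_i$. For small $\delta_0$ the halves move within angle $1/100$ of $\pm e_i$. This gives four families of carriers of generation $0$. We treat each family separately, taking its point $z_i$ as the origin.

Fix two spherical caps of radius $1/100$, one about the axis $\pm e_i$ of the family and one about a direction at angle $1/5$ from it. Even generations will have directions in the first cap and odd generations in the second. For $j=0,\dots,11$ we divide generation $j$ into as few sets of at most $b^4$ carriers as possible, and apply Lemma \ref{lem:layer} to each set. The parents form generation $j+1$. For $j\le10$ they satisfy the assumptions on children in the next step, since $3r_j\le r_{j+1}/2$. Generation $12$ has at most $CNb^{-48}=Cb^{1/2}$ members, and we dismantle them by Lemma \ref{lem:station}.

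The directions and the stations are chosen beforehand, one at a time. Call a set \emph{light} if it meets at most $b^{-1/4}m^{1/1000}$ members of $\mathcal F$. For a carrier of generation $j$ with direction $\omega$ we require the following.
\begin{enumerate}
\item[(a)] The angle between $\omega$ and each earlier direction of the family is at least $b^{-17}$.
\item[(b)] For $l\in\{j-1,j\}$ with $0\le l\le11$, the $b^{-17}r_l$-neighbourhood of the segment $[r_l/2,3r_l]\,\omega$ is light.
\item[(c)] If $j=12$, the station lies on $[R/\Lambda,2R/\Lambda]\,\omega$, at distance at least $3R(c_*)$ from the earlier stations, and the ball of radius $2R(c_*)$ about it is light.
\end{enumerate}
To see that this is possible, choose the direction and the distance of the station uniformly at random. For $j=0$ choose the direction of splitting at random; the direction of each half then has a bounded density. Condition (a) fails with probability $O(Nb^{-51})$. A given segment meets the set in (b) with probability $O(b^{-34})$, since its radial projection lies on a great circle. By \eqref{eq:packing} it meets the ball in (c) with probability at most $C(\Lambda R(c_*)/R)^3\le b^{-3/8}$. By Markov's inequality these sets are light with probability $1-o(1)$. The station is too close to an earlier one with probability at most
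\[
Cb^{1/2}\big(\Lambda R(c_*)/R\big)^4\le C\Lambda^4b^{-\eps/10}=o(1).
\]
So a suitable choice exists at each step.

The diagram has at most $b^{110}$ vertices and is standard. We choose the perturbations by Lemma \ref{lem:separation} and realize it by Lemma \ref{lem:realization}. To each site or station we attach the ball of radius $R(c)$ about it, where $c$ is the mass of its pieces. The bounds on $c$ follow from \eqref{eq:exponents}.

In step $j$ we have $R(c)\le Cb^{-17.7}r_j$. The balls of one step are therefore disjoint, by (a) and Lemma \ref{lem:layer}, and light, by (b). Balls of different steps are disjoint because $r_{j+1}\ge br_j$. The balls of the stations are disjoint by (c), and they lie outside the others because $R/\Lambda\ge br_{11}$. Balls of different families lie in cones of half-angle $1/4$ about $\pm e_1,\pm e_2$, at distance at least $r_0/3$ from the apexes. As the apexes are within $3\delta_0r_0$ of $z$, these balls are disjoint too.

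All moves take place at times $\lesssim T$ and within distance $3R/\Lambda$ of $z$, and all speeds are $O(V)$. Since $VT=R/\Lambda$, the legs of the new masses lie in $B(z,R/2)$. So do the new balls, which contain the released legs.

It remains to verify Definition \ref{def:task}. Condition (1) holds because $T(c)/T\ge b^{\eps/100}$. For (2) we take the site or station itself as one of the two points. At a station the second point is the position at time $T(c)$ of a piece released in a push. The bounds \eqref{eq:sep} for size $c$ follow from those for size $m$, as the realization moves legs by at most $b^C$. Finally, the number of segments which meet a new ball is at most $b^{-1/4}m^{1/1000}+b^C\le c^{1/1000}$. The conditions for a final task are immediate, since $T_*<1$.
\end{proof}

Let $m\ge m_0$ and let $\omega$ be a unit vector. We let a carrier of mass $a$ leave the origin at time $0$ with velocity $V\omega$, and dismantle it at the station $(R/\Lambda)\omega$. By Lemmata \ref{lem:station}, \ref{lem:separation} and \ref{lem:realization} this gives a realized diagram of size $m$ and, as in the preceding proof, a task of size $c_*$. We apply Proposition \ref{prop:step} repeatedly until only final tasks remain. We call the resulting motion on $[0,T_*]$ the \emph{cascade} of size $m$ and direction $\omega$. Apart from the first leg of the first carrier, it lies in the ball of radius $R(c_*)$ about the station.

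In the cascade two clusters come within distance $2$ only during a common collision or splitting. For two clusters of the same diagram, or of a diagram and one of its descendants, this follows from Lemmata \ref{lem:separation} and \ref{lem:realization}. Any other two diagrams lie in the concentric halves of disjoint balls.

We call the pieces of the final tasks \emph{bodies}. Every cluster of the cascade is a union of bodies. Let $\mu_i$ be the mass of the body $i$ and $x_i^0(s)$ its position in the cascade. We say that a body \emph{belongs} to a diagram of size $m$ from time $0$ if it is part of a new mass, and from time $T(m)/2$ if it is part of the task. It continues to belong to it until time $T(c)/2$, where $c$ is the size of the task into which it is released, or until $T_*$ if that task is final. The bodies of the first carrier belong to the first diagram from time $0$.

\begin{proposition}\label{prop:shadow}
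There is an exact solution $(x_i)$ of \eqref{eq:clusters} on $[0,T_*]$, for the bodies of a cascade, such that
\begin{equation}\label{eq:close}
|x_i(s)-x_i^0(s)|\le m^{-2}\quad\text{while the body $i$ belongs to a diagram of size $m$.}
\end{equation}
At time $T_*$ the velocities differ from those of the cascade by at most $1$.
\end{proposition}

\begin{proof}
Let $\mathcal K$ be the closed convex set of continuous paths satisfying \eqref{eq:close}. It is not empty, because the jumps of $x^0$ are exponentially small. We construct a map $\tilde x\mapsto x$ of $\mathcal K$ into itself. A \emph{group} at time $s$ is a maximal set of bodies which lie in one cluster of the cascade at time $0$ and have not been separated by a splitting of time at most $s$.

For each splitting $\ell$, of time $\tau_\ell$, choose bodies $i,i'$, one in each part. Put $y_\ell^0=x_i^0-x_{i'}^0$ and
\[
A_\ell(s)=-\sum_j\mu_j\int_0^1D^2\phi\big(\tilde x_{i'}+\theta(\tilde x_i-\tilde x_{i'})-\tilde x_j\big)\,d\theta .
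\]
Then $A_\ell(\tilde x_i-\tilde x_{i'})$ is the difference of the right hand sides of \eqref{eq:clusters} for $i$ and $i'$. Let $s_\ell$ be the end of the last collision in which $i$ and $i'$ are part of the piece, and let $s_\ell=0$ if there is none. Let $Z$ be the matrix solution of
\[
\ddot Z=A_\ell Z\ \text{ on }[0,\tau_\ell],\qquad Z(s_\ell)=I,\quad\dot Z(s_\ell)=0 .
\]

\emph{Step 1. On $[s_\ell,\tau_\ell]$ the matrix $Z$ is invertible and $P=\dot ZZ^{-1}\ge0$.} The matrix $P$ is symmetric and solves $\dot P=A_\ell-P^2$. We use the classical comparison principle for Riccati equations \cite{Re}: if $Q$ is symmetric, $\dot Q+Q^2\le A_\ell$ on an interval, and $P\ge Q$ at its left end, then $P$ exists and satisfies $P\ge Q$ on the whole interval.

If the group of $i$ and $i'$ has mass $M$ and no other group is within distance $2$ of it in the cascade, then $A_\ell=\gamma M$, since the group has diameter at most $r_*$. If the group is the carrier in a collision, then $A_\ell\ge\gamma M-\gamma c/2\ge0$ by Lemma \ref{lem:realization}. In both cases we take $Q=0$.

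In the remaining case the group is a part, of mass $M_1$, of a cluster of mass $M=M_1+M_2$ which has just split at a time $\tau$. Let $r(s)$ be the relative position \eqref{eq:split}. By \eqref{eq:close},
\[
A_\ell\ge\gamma M_1-M_2D^2\phi(r)-CMm^{-2}\ge-M_2D^2\phi(r).
\]
Put $Y=\dot\rho\,n\otimes n+\rho\,(I-n\otimes n)$, where $\rho$ and $\dot\rho$ are evaluated at $\sqrt M(s-\tau)$. Then $\ddot Y=-MD^2\phi(r)Y$. Hence $S=\dot YY^{-1}$ satisfies $\dot S+S^2=-MD^2\phi(r)$. Moreover $S\ge0$ and $S(\tau)=\sqrt{\gamma M}$. So $Q=(M_2/M)S$ satisfies $Q\ge0$ and $\dot Q+Q^2\le A_\ell$. On the leg before $\tau$ we have $A_\ell=\gamma M$. As $M_2/M\le1-b^{-C}$, inequality \eqref{eq:leg} gives
\[
P(\tau)\ge\sqrt{\gamma M}\,\tanh\big(b^{-C}m^{1/4}\big)\ge Q(\tau).
\]
This proves the claim.

\emph{Step 2. The relative positions.} Put $y_\ell(s)=Z(s)Z(\tau_\ell)^{-1}y_\ell^0(\tau_\ell)$. We claim that, for $s\le\tau_\ell$,
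\begin{equation}\label{eq:offset}
|y_\ell(s)-y_\ell^0(s)|\le e^{-m^{1/5}}\quad\text{while $i,i'$ belong to a diagram of size $m$.}
\end{equation}
By Step 1, $y_\ell\cdot\dot y_\ell\ge0$ on $[s_\ell,\tau_\ell]$. Thus $|y_\ell|$ is non-decreasing there and is at most $1$. On a subinterval of length $D$ where $A_\ell=\gamma M$, it grows at least by the factor $\cosh(\sqrt{\gamma M}D)$.

Suppose that $\ell$ is a vertex of the diagram in question. Before the last leg $y_\ell^0=0$, and \eqref{eq:offset} follows from \eqref{eq:leg}. On the last leg $y_\ell-y_\ell^0$ solves $\ddot y=\gamma My$ and vanishes at $\tau_\ell$. So its norm is bounded by the norm at the beginning of the leg, where both terms are exponentially small by \eqref{eq:leg}.

Otherwise the two bodies are released in one piece into a task of size $c$, and this piece is isolated between the times $T(c)/\Lambda(c)$ and $T(c)$. Hence on $[s_\ell,T(c)/2]$ both $y_\ell$ and $y_\ell^0$ are bounded by $\exp(-\sqrt{\gamma c}\,T(c)/3)$, where $\sqrt c\,T(c)\ge m^{2/5}$. If $s_\ell>0$, the piece is new and undergoes at most two collisions in $[0,s_\ell]$. Solving backwards from $s_\ell$, where $\dot y_\ell=0$, we lose a factor at most $\exp(b^C+\sqrt{\gamma c}\,s_\ell)$ by Gronwall's lemma. Since $s_\ell\le T(c)/\Lambda(c)$, this proves \eqref{eq:offset}.

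At the time of a splitting of the group of $i$ and $i'$, the derivative of $y_\ell-y_\ell^0$ obeys the same bound up to a factor $C\sqrt M$, because this difference solves $\ddot y=\gamma My$ on the preceding leg.

\emph{Step 3. The centres of mass.} The pairs $(i,i')$ of the future splittings of a group form a spanning tree of that group. So the conditions $x_i-x_{i'}=y_\ell$ determine the positions of its bodies relative to its centre of mass. By \eqref{eq:offset} these differ from their values in the cascade by at most $m^2e^{-m^{1/5}}$. With these relative positions, we let each centre of mass move under the total force exerted by the other groups. The initial data are those of the cascade, and at each splitting we continue the positions and velocities of the bodies continuously. This defines $x$.

Let $E$ bound the errors in the positions and velocities of the centres of mass in a diagram of size $m$. As long as $x$ satisfies \eqref{eq:close}, groups interact only at the vertices of the cascade. By Gronwall's lemma, one vertex together with the adjacent legs replaces $E$ by at most $e^{b^C}(E+e^{-m^{1/5}})$. New masses have no initial error. If the clusters of the task have errors at most $e^{-m^{1/6}}$, then after all the vertices
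\[
E\le\exp\big(b^C-m^{1/6}\big)\le\exp\big(-c^{1/6}\big)
\]
for each size $c\le b^{-1/5}m$. This is the same assumption for the next tasks. By induction $x$ satisfies \eqref{eq:close} with room to spare, and also the bound on the final velocities.

The map $\tilde x\mapsto x$ is continuous, and its image is equicontinuous. By Schauder's theorem it has a fixed point. At the fixed point, $\ddot y_\ell=A_\ell y_\ell$ says that the residuals in \eqref{eq:clusters} agree for all bodies of a group. The equation for the centre of mass says that their weighted mean is zero. Hence $x$ solves \eqref{eq:clusters}.
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $\R^4\times\{0\}$ is invariant under the dynamics, it is enough to construct the solution in $\R^4$. Take cascades of rapidly increasing sizes $m_k$ and directions $\omega_k=(\cos2^{-k},\sin2^{-k},0,0)$. Let $a_k$ and $V_k$ be the mass and the speed of the first carrier of the $k$-th cascade. Let $d_k$ be the distance of its station from the origin, and $B_k$ the ball about the station which contains the rest of the cascade.

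By \eqref{eq:exponents} and \eqref{eq:packing}, both $a/V^2$ and $\Lambda R(c_*)/R$ tend to zero as $m\to\infty$. We may therefore assume that $d_{k+1}\ge10d_k$, that $V_{k+1}\ge10V_k$, that the radius of $B_k$ is at most $2^{-k-3}d_k-10$, and that
\begin{equation}\label{eq:sum}
100\,\|\nabla\phi\|_\infty\sum_k\frac{a_k}{V_k^2}<\frac1{20}.
\end{equation}
Then $B_k$ is at distance at least $10$ from all the other cascades. Only the first legs of different cascades come near each other.

For each $k$ take the solution of Proposition \ref{prop:shadow} and put $t=T_*-s$. Our initial configuration is the union of their states at $t=0$. Each body lies in the ball of a final task. These balls are disjoint and have radius at least $1$. Each contains at most $m_0N(m_0)$ particles, with speeds at most $\sqrt{m_0}+1$. Hence \eqref{eq:data} holds.

The partial dynamics of radius $2d_n$ involves exactly the first $n$ cascades. We claim that in it every particle stays within distance $1/10$ of its position in its own, isolated, cascade solution. As long as this holds, the only additional interactions are between the first carriers $j<k$, and they require $s\le10/V_k$. So the carrier $k$ is unperturbed while $s\ge10/V_k$. Afterwards the acceleration of each of its particles is bounded, in both solutions, by
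\[
\|\nabla\phi\|_\infty\sum_{l:\ s\le10/V_l}a_l .
\]
Integrating twice and using \eqref{eq:sum}, we see that the deviation is less than $1/20$. The claim follows by continuity. In particular, the particles of the carrier $k\le n$ satisfy
\begin{equation}\label{eq:arrival}
|q_i(t)|\le(T_*-t)V_k+\tfrac15\qquad\text{for }\ 0\le T_*-t\le10/V_k .
\end{equation}
Thus at least $a_n$ particles lie in the unit ball at time $T_*$.

For $T_*-t\ge10/V_n$ the cascades with index larger than $n$ interact with no other cascade. So these partial dynamics converge on $[0,T_*)$ to a solution of \eqref{eq:newton}. It satisfies \eqref{eq:arrival} for every $k$, which gives (2). Let $\Theta<T_*$. At times $s\ge T_*-\Theta$ every body belongs to a diagram of bounded size, because $T(c)\to0$ as $c\to\infty$. The accelerations, and hence the velocities, are therefore uniformly bounded on $[0,\Theta]$.

Uniqueness follows by the usual iteration \cite{La,FD}. Let $q$ and $\tilde q$ be tempered solutions in $\R^d$ on $[0,\Theta]$, with our initial data and a common exponent $\alpha$. Put $\Delta(r,t)=\max_{|q_i^0|\le r}|q_i(t)-\tilde q_i(t)|$. For large $r$, a particle which starts in $B(0,2r)$ interacts only with particles which start within distance $Cr^\alpha$ of it. By \eqref{eq:data} there are at most $Cr^{d\alpha}$ of those. Hence for $r\le r'\le2r$,
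\[
\Delta(r',t)\le Cr^{d\alpha}\int_0^t(t-t')\,\Delta(r'+Cr^\alpha,t')\,dt' .
\]
Iterating $n\asymp r^{1-\alpha}$ times gives $\Delta(r,t)\le Cr^\alpha(Cr^{d\alpha})^n/(2n)!$. This tends to zero as $r\to\infty$, since $d\alpha<2(1-\alpha)$. So $q=\tilde q$, and (1) is proved.

A tempered solution on $[0,T_*]$ would thus coincide with ours on $[0,T_*)$. But the particles of the carrier $k$ start in $B_k$ and reach the unit ball before time $T_*$. They travel a distance comparable to $|q_i^0|$, which is incompatible with temperedness as $k\to\infty$. This proves (3).
\end{proof}

\begin{remark}
The initial positions can be taken pairwise distinct. Each cascade is a finite system, so a sufficiently small perturbation of its initial state changes its positions and velocities on $[0,T_*]$ by less than $1/100$. The proof of Theorem \ref{thm:main} is not affected by such changes.
\end{remark}

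\end{document}
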